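# The Johnson filtration of homology spheres in all degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pitsch and Riba proved that $\lambda_2+3\lambda-18\lambda^2$ vanishes on homology spheres with a Heegaard gluing map in the fifth term $J_5$ of the Johnson filtration. We prove the converse, and we classify homology spheres up to $J_k$-equivalence for all $k\le 10$. For every $k$, we determine all rational finite type invariants that vanish on $J_k$, and we classify $J_k$-equivalence up to a finite group. In particular, Ohtsuki's invariants satisfy $\lambda_n=\binom{6\lambda}{n}$ on $J_{2n+1}$. We also prove that the Casson invariant maps every $J_k$ onto $\mathbb Z$ in every genus $g\ge2$.

## 1. Introduction

Let $\mathcal M$ be the mapping class group of the genus $g$ surface $\Sigma_{g,1}$ with one boundary component. Put $\pi=\pi_1(\Sigma_{g,1})$ and $H=H_1(\Sigma_{g,1})$, and write $\Gamma_k$ for lower central series. The Johnson filtration is
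$$J_k=\ker\big(\mathcal M\to \operatorname{Aut}(\pi/\Gamma_{k+1}\pi)\big),$$
and $\mathcal T=J_1$ is the Torelli group.

Let $\mathcal S$ be the monoid of oriented integral homology 3-spheres under connected sum. Regluing the standard Heegaard splitting of $S^3$ by $\phi\in\mathcal T$ gives $S^3_\phi\in\mathcal S$. For an invariant $F$ we write $F(\phi)=F(S^3_\phi)$.

Two homology spheres are *$J_k$-equivalent* if one is obtained from the other by cutting along an embedded $\Sigma_{g,1}$, for some $g$, and regluing by an element of $J_k$. Using $\Gamma_k\mathcal T$ instead defines *$Y_k$-equivalence*. Both are equivalence relations. A homology sphere is $J_k$-equivalent to $S^3$ if and only if it equals $S^3_\phi$ with $\phi\in J_k$ in some genus (see [MM, Lemma 2.1] and [F]).

Let $\mathcal C_n$ be the abelian group generated by connected vertex-oriented trivalent graphs with $2n$ vertices, modulo the AS and IHX relations. Put $\mathcal C_n^{\mathbb Q}=\mathcal C_n\otimes\mathbb Q$. Write the LMO invariant and the Ohtsuki series as
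$$\log Z(M)=\sum_{n\ge1}z_n(M),\qquad z_n(M)\in\mathcal C_n^{\mathbb Q},$$
$$\operatorname{Oh}(M)=1+\sum_{n\ge1}\lambda_n(M)(q-1)^n=\exp\sum_{n\ge1}\ell_n(M)h^n,\qquad q=e^h .$$
If $\lambda$ is the Casson invariant, then $\ell_1=\lambda_1=6\lambda$ and $\ell_2=\lambda_2+3\lambda-18\lambda^2$.

### Previous results

* All homology spheres are $J_k$-equivalent for $k=2$ (Morita [Mo1]), $k=3$ (Pitsch [P]) and $k=4$ (Faes [F]).
* Hain [Hain] proved that $\lambda(J_k)\neq0$ for all $k$ when $g\geq 3$. Faes [F] proved that $\lambda(J_4)=\mathbb Z$ for $g\ge2$, and left open whether surjectivity fails for some $k\ge5$.
* Pitsch and Riba [PR], building on Morita, Sakasai and Suzuki [MSS], proved that $\ell_2$ vanishes on $J_5$. Since $\ell_2=24$ on the Poincaré sphere, $J_5$-equivalence is nontrivial.
* Naef and Willwacher [NW], improving on [MSS] and on Kupers and Randal-Williams [KuRW], proved that the Johnson homomorphism of the rational Torelli Lie algebra is stably injective in all degrees $\ge3$.

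### New results

**Theorem A.** *For all $g\ge2$ and $k\ge2$, the homomorphism $\lambda:J_k\to\mathbb Z$ is surjective.*

In particular, the Birman–Craggs homomorphism $\lambda \bmod 2$ vanishes on no term of the Johnson filtration.

**Theorem B.** *Let $k\ge3$ and $n=\lfloor (k-1)/2\rfloor$.*

1. *In every genus, $z_2,\dots,z_n$ vanish on $J_k$. Hence, for $\phi\in J_k$,*
$$\lambda_i(\phi)=\binom{6\lambda(\phi)}{i}\qquad(1\le i\le n).$$
2. *The map $(z_2,\dots,z_n)$ induces a group homomorphism $\mathcal S/J_k\to\bigoplus_{i=2}^n\mathcal C_i^{\mathbb Q}$. Its kernel is finite and its image is a lattice of full rank.*
3. *A rational finite type invariant is invariant under $J_k$-equivalence if and only if it is a polynomial in the coordinates of $z_2,\dots,z_n$. It vanishes on $J_k$ in every genus if and only if it lies in the ideal generated by these coordinates.*

The main theorem of [PR] is the case $k=5$ of part 1.

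**Theorem C.** *For $3\le k\le10$, the homomorphism in Theorem B(2) is injective. Thus the following are complete invariants of $J_k$-equivalence.*

| $k$ | complete invariant | $\mathcal S/J_k$ |
|---|---|---|
| $5,6$ | $\ell_2$ | $\mathbb Z$, generated by the Poincaré sphere |
| $7,8$ | $(\ell_2,\ell_3)$ | $\mathbb Z^2$ |
| $9,10$ | $(\ell_2,\ell_3,z_4)$ | $\mathbb Z^4$ |

*In particular, a homology sphere has a gluing map in $J_5$ if and only if it has one in $J_6$, if and only if $\lambda_2+3\lambda-18\lambda^2=0$.*

The preprint [NW] is used only for Theorems B and C with $k\ge9$. For $k\ge11$ we do not decide whether the finite kernel in Theorem B(2) is trivial.

### Method

Given [NW], the approach of [MSS, PR] shows that on $J_{2n+1}$ the invariant $z_n$ is $\lambda$ times a constant. The orientation-reversal argument of [PR] determines this constant only for even $n$. That approach also gives no information on the index of $\lambda(J_k)$ in $\mathbb Z$, which is needed for a converse.

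One construction solves both problems. We find Torelli elements that are products of very divisible powers of Dehn twists. Modulo a very divisible integer, their Casson invariant is prescribed and their higher $z_n$ vanish. These elements come from Deligne's theorem on the central extension of $\mathrm{Sp}_{2g}(\mathbb Z)$. That theorem has been used to disprove residual finiteness for high-dimensional mapping class groups [KrRW], and for quotients of mapping class groups by lower central subgroups of the Torelli group [Q].

## 2. Results used

Let $\overline{\mathcal C}_n$ be the image of $\mathcal C_n$ in $\mathcal C_n^{\mathbb Q}$. It is a lattice. Let $\theta\in\mathcal C_1$ be the theta graph.

**(F1) Morita's formula** [Mo2]. Let $\tau:\mathcal T\to\Lambda^3H$ be the first Johnson homomorphism, whose kernel is $J_2$. There is an integer-valued bilinear form $\beta$ on $\Lambda^3H$ such that
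$$\lambda(\phi\psi)=\lambda(\phi)+\lambda(\psi)+\beta(\tau\phi,\tau\psi)\qquad(\phi,\psi\in\mathcal T).$$
So for $d\ge1$ the set
$$V_d=\{\phi\in\mathcal T:\ \tau(\phi)\in d\Lambda^3H,\ \lambda(\phi)\in d\mathbb Z\}$$
is the kernel of a homomorphism from $\mathcal T$ to a finite group.

**(F2) The LMO invariant.** Each $z_n$ is additive under connected sum, and $z_1=\varepsilon_0\lambda\theta/2$ for a sign $\varepsilon_0$ fixed by conventions [LMO]. The rational finite type invariants form the polynomial algebra on the coordinates of the $z_n$ [Le1]. The linear extension of $z_n$ to $\mathbb Z\mathcal T$ vanishes on the $(2n+1)$-st power of the augmentation ideal [Le1, GL, CHM]. Finally, $\ell_n=W(z_n)$, where $W$ is the $\mathfrak{sl}_2$ weight system for a suitable invariant metric [O1].

**(F3) Clasper theory** ([Hab]; see also [O2, §10.3] and [CHM]). The quotient $\mathcal S/Y_k$ is a finitely generated abelian group, and $\lambda:\mathcal S/Y_3\to\mathbb Z$ is an isomorphism. The invariant $z_n$ factors through $\mathcal S/Y_{2n+1}$.

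Put $G_d=\ker(\mathcal S/Y_{d+1}\to\mathcal S/Y_d)$. For $n\ge2$ we have $G_{2n-1}=0$, and surgery gives a surjection $\mathcal C_n\to G_{2n}$. Its composite with $z_n$ is, up to sign, the natural map $\mathcal C_n\to\mathcal C_n^{\mathbb Q}$.

The spaces $\mathcal C_2^{\mathbb Q},\mathcal C_3^{\mathbb Q},\mathcal C_4^{\mathbb Q}$ have dimensions $1,1,2$ [O2].

**(F4) Comparison of filtrations.** *Let $k\ge3$, and let $g$ be large in terms of $k$. Every element of $J_k\cap\ker\lambda$ has a positive power in $\Gamma_k\mathcal T$.*

For $k\le7$ this follows from work of Hain, Morita and [MSS]; it is stated for $\Sigma_{g,1}$ in [PR, §2.3].

For larger $k$, we use [NW, Theorem 1] together with Hain's description of the Torelli Lie algebra [Hain]. They give the injectivity of
$$(\Gamma_j\mathcal T/\Gamma_{j+1}\mathcal T)\otimes\mathbb Q\longrightarrow (J_j/J_{j+1})\otimes\mathbb Q\qquad(j\ge3,\ g\ge3j).$$
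So an element of $J_{j+1}$ with a positive power in $\Gamma_j\mathcal T$ has one in $\Gamma_{j+1}\mathcal T$. Statement (F4) follows by induction.

**(F5) Symplectic groups.** Let $g\ge2$. For every $N\ge1$, the $N$-th powers of the transvections along primitive vectors generate a finite-index subgroup of $\mathrm{Sp}_{2g}(\mathbb Z)$ (Mennicke [Me]).

Let $\widetilde{\mathrm{Sp}}_{2g}(\mathbb Z)$ be the preimage of $\mathrm{Sp}_{2g}(\mathbb Z)$ in the universal cover of $\mathrm{Sp}_{2g}(\mathbb R)$. It is a central extension by $\pi_1\mathrm{Sp}_{2g}(\mathbb R)=\mathbb Z$. Each of its finite-index subgroups contains $2\mathbb Z$ (Deligne [D]).

## 3. Congruent framings

For an oriented link $L\subset S^3$ with integral framing $f$, let $\Lambda_f$ be the linking matrix, $\sigma_f$ its signature, and $M_f$ the result of surgery.

**Lemma 3.1.** *Given $n,d\ge1$, there is $N\ge1$ with the following property. Let $L$ be any link, and let $f\equiv f'\pmod N$ be framings such that $\Lambda_f$ and $\Lambda_{f'}$ are unimodular. Then*
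$$\lambda(M_f)-\lambda(M_{f'})-\varepsilon_0\frac{\sigma_f-\sigma_{f'}}8\in d\mathbb Z,$$
$$z_i(M_f)-z_i(M_{f'})\in d\,\overline{\mathcal C}_i\qquad(2\le i\le n).$$

It is essential that $N$ does not depend on $L$.

*Proof.* We recall the Århus formula [BGRT]. The degree of a diagram is half its number of vertices, and a strut is a component with no trivalent vertex.

Present $L$ as the closure of a string link with $r$ strands. Let $\check Z_f$ be its LMO-normalized Kontsevich integral, a series of diagrams on $r$ intervals. With $\chi$ the symmetrization isomorphism,
$$\chi^{-1}\check Z_f=\exp\Big(\tfrac12\sum_{a,b}(\Lambda_f)_{ab}\,\mathrm{strut}_{ab}\Big)\sqcup Y_f,$$
where $Y_f$ contains no struts. Define $A_f$ by gluing the legs of each diagram of $Y_f$ in pairs in all ways, with weight $-(\Lambda_f^{-1})_{ab}$ for a pair labelled $a,b$. Then
$$Z(M_f)=Z_+^{-\sigma_+}Z_-^{-\sigma_-}A_f,$$
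where $\sigma_\pm$ count the positive and negative eigenvalues of $\Lambda_f$.

Bar-Natan and Lawrence [BL, §3] computed $Z_\pm=\langle\Omega,\Omega\rangle^{-1}\exp(\mp\theta/16)$, where $\langle\Omega,\Omega\rangle$ is a fixed series with constant term $1$. Therefore
$$\log Z(M_f)=\log A_f+r\log\langle\Omega,\Omega\rangle+\frac{\sigma_f}{16}\,\theta. \tag{1}$$

Call an expression *tame* if it has the form $D^{-1}P(f,\Lambda_f^{-1})$, where:

* $D$ is a positive integer depending only on $n$;
* $P$ is a polynomial in the entries of $f$ and $\Lambda_f^{-1}$, whose coefficients are integral combinations of diagrams that may depend on $L$ but not on $f$.

We show in four steps that the part of $\log A_f$ of degree $\le n$ is tame.

*Step 1: $\check Z_f$ is tame in degrees $\le4n$.* Use the combinatorial formula with a rational associator [LM]. It expresses $\check Z_0$ as a composite of factors, each with constant term $1$. Each factor is obtained from one of finitely many fixed rational series by doubling, reversing and adding strands. These operations preserve integral combinations of diagrams.

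A term of degree $\le4n$ in the composite uses a nonconstant term from at most $4n$ factors. Its denominator therefore divides an integer depending only on $n$. (Sharper bounds are in [Le2].) Passing from $\check Z_0$ to $\check Z_f$ multiplies by $\prod_a\exp(f_a\Theta_a/2)$, where $\Theta_a$ is an isolated chord on strand $a$. This preserves tameness.

*Step 2: $Y_f$ is tame in degrees $\le4n$.* A diagram of degree $\le4n$ meets at most $8n$ strands. Up to relabelling and omitting empty strands, there are finitely many such diagrams. So $\chi^{-1}$ introduces only denominators bounded in terms of $n$. We then obtain $Y_f$ by deleting all diagrams that contain a strut.

*Step 3: $A_f$ is tame in degrees $\le n$.* Gluing legs preserves the number of trivalent vertices. A strutless diagram with at most $2n$ trivalent vertices has at most $6n$ legs, and so has degree at most $4n$. The gluing weights are integral polynomials in the entries of $\Lambda_f^{-1}$.

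*Step 4.* Since $A_f$ has constant term $1$, its logarithm is tame in degrees $\le n$. So is the projection of that logarithm to connected diagrams.

Let $D$ be the resulting denominator and put $N=dD$. The matrices $\Lambda_f$ and $\Lambda_{f'}$ are unimodular and congruent modulo $N$, so their inverses are integral and congruent modulo $N$. Subtracting the two instances of (1) gives
$$z_i(M_f)-z_i(M_{f'})-\delta_{i1}\frac{\sigma_f-\sigma_{f'}}{16}\theta\in d\,\overline{\mathcal C}_i\qquad(1\le i\le n).$$
Since $z_1=\varepsilon_0\lambda\theta/2$ and $\overline{\mathcal C}_1=\mathbb Z\theta$, the lemma follows. ∎

## 4. Products of high powers of Dehn twists

Write $S^3=\mathcal H_-\cup(\Sigma_g\times[0,1])\cup\mathcal H_+$, with gluing maps going from $\partial\mathcal H_-$ to $\partial\mathcal H_+$. Choose a symplectic basis $a_i,b_i$ of $H$ such that the $b_i$ bound in $\mathcal H_-$ and the $a_i$ bound in $\mathcal H_+$.

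Write $u=(u',u'')$ for the $a$- and $b$-coordinates of a vector. The intersection form is $\omega(u,v)=u'\cdot v''-u''\cdot v'$. For $x\in\mathbb R$, put
$$t_c^x(u)=u+x\,\omega(c,u)\,c .$$
For an oriented simple closed curve $c$, let $T_c$ be the Dehn twist, with its direction chosen so that it acts on $H$ as $t_c^1$.

Fix curves $c_1,\dots,c_r$ in $\Sigma_{g,1}$. For $x\in\mathbb Z^r$, put
$$w(x)=T_{c_r}^{x_r}\cdots T_{c_1}^{x_1}.$$
Place $c_i$ at height $i/(r+1)$, and let $L$ consist of these curves together with one meridian of each. By Lickorish's trick and the slam-dunk move, $S^3_{w(x)}$ is integral surgery on $L$. Here $c_i$ has the surface framing and its meridian has framing $\varepsilon x_i$, for a universal sign $\varepsilon$. Call this framing $f(x)$. The link $L$ does not depend on $x$, and $M_{f(0)}=S^3$.

Let $X=\operatorname{diag}(x_i)$, and let $Q$ be the symmetric matrix with $Q_{ij}=c_i'\cdot c_j''$ for $i\le j$. The linking number of a lower curve $u$ with a higher curve $v$ is $\varepsilon' u'\cdot v''$, for a universal sign $\varepsilon'$. So the linking matrix is
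$$\begin{pmatrix}\varepsilon'Q&I\\ I&\varepsilon X\end{pmatrix}.$$
For $r=1$ and $c_1=a_1+b_1$, the Heegaard description gives $H_1(S^3_{w(x)})=\mathbb Z/(1+x)$. This forces $\varepsilon'=-\varepsilon$. After orienting the meridians suitably, we have
$$\Lambda_{f(x)}=\varepsilon\begin{pmatrix}-Q&I\\ I&X\end{pmatrix}. \tag{2}$$
In particular $\sigma_{f(0)}=0$.

The next lemma is a form of the classical relation between signatures and the Maslov index. We prove it because the exact constant matters.

**Lemma 4.1.** *Suppose $w(x)\in\mathcal T$, so that*
$$\gamma(s)=t_{c_r}^{sx_r}\cdots t_{c_1}^{sx_1}\qquad(0\le s\le1)$$
*is a loop in $\mathrm{Sp}_{2g}(\mathbb R)$. Let $\mu\in\mathbb Z$ be its class. Then $\sigma_{f(x)}=\pm4\mu$, with a universal sign.*

*Proof.* Let $(C_s\ D_s)$ be the lower block row of $\gamma(s)$. We use two standard facts. First, $\det(\zeta C_s+D_s)\ne0$ when $\operatorname{Im}\zeta>0$. Second, $\det(iC+D)$ restricts to the determinant on the maximal compact subgroup $U(g)$. We may therefore identify $\mu$ with the winding number of $s\mapsto\det(iC_s+D_s)$.

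Let $P$ and $R$ be the $g\times r$ matrices with columns $c_i'$ and $c_i''$ respectively. Let $K$ be the strictly lower triangular matrix with $K_{ji}=\omega(c_j,c_i)$ for $i<j$. Then $P^TR-K=Q$.

Apply the factors of $\gamma(s)$ successively to the vector $(\zeta y,y)$, where $y\in\mathbb C^g$. The $j$-th factor adds a multiple $\xi_jc_j$, and
$$\xi=sX\big((P^T-\zeta R^T)y+K\xi\big).$$
The second component of the final vector is $y+R\xi$. Hence
$$\zeta C_s+D_s=I+R\,(I-sXK)^{-1}sX\,(P^T-\zeta R^T).$$
Using $\det(I+AB)=\det(I+BA)$ and $\det(I-sXK)=1$, we obtain
$$\det(\zeta C_s+D_s)=\det\big(I+sX(Q-\zeta R^TR)\big)=(-1)^r\det S(s,\zeta), \tag{3}$$
where
$$S(s,\zeta)=\begin{pmatrix}\zeta R^TR-Q&I\\ I&sX\end{pmatrix}.$$

Consider invertible complex symmetric matrices $S$ with positive semidefinite imaginary part. If $Sv=\nu v$, then $(\operatorname{Im}\nu)|v|^2=\bar v^T(\operatorname{Im}S)v\ge0$. So each eigenvalue has an argument in $[0,\pi]$. The sum $\alpha(S)$ of these arguments is a continuous choice of $\arg\det S$. For real $S$, it is $\pi$ times the number of negative eigenvalues.

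For $s\in\{0,1\}$ we have $\gamma(s)=I$. By (3), $\det S(s,i\eta)$ is then constant for $\eta\ge0$, and so $\alpha(S(s,0))=\alpha(S(s,i))$. Applying (3) with $\zeta=i$ gives
$$\alpha(S(1,0))-\alpha(S(0,0))=\alpha(S(1,i))-\alpha(S(0,i))=2\pi\mu .$$
Thus $S(1,0)$ has $2\mu$ more negative eigenvalues than $S(0,0)$, which has signature $0$. By (2), $\sigma_{f(x)}=-4\varepsilon\mu$. ∎

**Proposition 4.2.** *Let $g\ge2$ and $m\in\mathbb Z$. There is a sequence $w_1,w_2,\dots$ in $\mathcal T$ such that:*

1. *$w_j$ is a product of $j!$-th powers of elements of $\mathcal M$;*
2. *for each $d\ge1$ and $n\ge2$, and all sufficiently large $j$,*
$$\lambda(w_j)\equiv m\pmod d,\qquad z_n(w_j)\in d\,\overline{\mathcal C}_n .$$

*Proof.* Lift each one-parameter subgroup $t_c^x$ to a one-parameter subgroup $\tilde t_c^{\,x}$ of the universal cover. Let $E\le\widetilde{\mathrm{Sp}}_{2g}(\mathbb Z)$ be generated by the elements $\tilde t_c^{\,j!}$ with $c\in H$ primitive. By (F5), the image of $E$ in $\mathrm{Sp}_{2g}(\mathbb Z)$ has finite index.

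Suppose that $E$ meets the central $\mathbb Z$ trivially. Then $E\cdot3\mathbb Z$ is a finite-index subgroup meeting $\mathbb Z$ in $3\mathbb Z$, which contradicts Deligne's theorem. So $E\cap\mathbb Z\ne0$. Hence $E$ has finite index, and Deligne's theorem gives $E\supset2\mathbb Z$.

We can therefore write either of the central elements $\pm2m$ as $\tilde t_{c_r}^{\,x_r}\cdots\tilde t_{c_1}^{\,x_1}$, with all $x_i$ divisible by $j!$. Represent the primitive classes $c_i$ by simple closed curves, and put $w_j=w(x)$. This element lies in $\mathcal T$ and satisfies property 1.

The loop of Lemma 4.1 has class $\pm2m$. Choose the sign so that $\sigma_{f(x)}=8\varepsilon_0m$. We have $f(x)\equiv f(0)\pmod{j!}$, $M_{f(0)}=S^3$ and $\sigma_{f(0)}=0$. So Lemma 3.1 gives property 2 as soon as $j!$ is divisible by the integer $N$ associated with $n$ and $d$. ∎

## 5. Proof of Theorem A

**Lemma 5.1.** *Let $U\le\mathcal T$ be a finite-index subgroup containing $J_k$, and let $(w_j)$ be as in Proposition 4.2. Then $w_j\in U$ for all large $j$.*

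*Proof.* Let $I_\pi$ be the augmentation ideal of $\mathbb Z\pi$. The abelian group $\mathbb Z\pi/I_\pi^{k+1}$ is free of some finite rank $b$, with graded pieces $H^{\otimes a}$ for $0\le a\le k$. A basis adapted to this filtration gives a representation $\rho:\mathcal M\to GL_b(\mathbb Z)$. By Magnus's theorem, $\ker\rho=J_k$. The image $\rho(\mathcal T)$ lies in the unitriangular group $UT_b(\mathbb Z)$.

By Mal'cev's theorem, every subgroup of a finitely generated nilpotent group is closed in the profinite topology [S]. Apply this to $\rho(U)\le UT_b(\mathbb Z)$, and to representatives of the finitely many other cosets of $\rho(U)$ in $\rho(\mathcal T)$. We obtain a finite-index normal subgroup $V\le UT_b(\mathbb Z)$ with
$$V\cap\rho(\mathcal T)\subset\rho(U).$$

Let $e$ be the index of $V$. A unitriangular matrix congruent to $I$ modulo $e$ is a product of $e$-th powers of elementary unitriangular matrices. It therefore lies in $V$.

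For large $j$, the order of $GL_b(\mathbb Z/e)$ divides $j!$, and so $\rho(w_j)\equiv I\pmod e$. Then $\rho(w_j)\in V\cap\rho(\mathcal T)\subset\rho(U)$. Since $\ker\rho\subset U$, we get $w_j\in U$. ∎

*Proof of Theorem A.* By (F1), $\lambda$ is a homomorphism on $J_k$. If it is not surjective, then $\lambda(J_k)\subset d\mathbb Z$ for some $d\ge2$, and so $J_k\subset V_d$.

Take the sequence of Proposition 4.2 with $m=1$. For large $j$, Lemma 5.1 gives $w_j\in V_d$, so $\lambda(w_j)\equiv0\pmod d$. But $\lambda(w_j)\equiv1\pmod d$ for large $j$, a contradiction. ∎

## 6. Proof of Theorem B

### Part 1

It suffices to show that $z_n(\phi)=0$ when $n\ge2$, $k=2n+1$ and $\phi\in J_k$. Stabilization preserves $S^3_\phi$ and membership in $J_k$. So we may assume that $g\ge3$ and that (F4) holds. Take the sequence $(w_j)$ of Proposition 4.2 with $m=\lambda(\phi)$.

Let $I_{\mathcal T}$ be the augmentation ideal of $\mathbb Z\mathcal T$, and let $B$ be the ring $\mathbb Z\mathcal T/I_{\mathcal T}^k$ modulo its additive torsion. Since $\mathcal T$ is finitely generated [J], $B$ is a finitely generated free abelian group. By (F2), $z_n$ induces an additive map $B\to\mathcal C_n^{\mathbb Q}$.

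Every element of $\mathcal T$ is unipotent in $B$, and $\Gamma_k\mathcal T$ maps to $1$. A unipotent element of finite order in a $\mathbb Q$-algebra equals $1$. By (F4), the group $J_k\cap\ker\lambda$ therefore maps to $1\in B$.

Fix $d\ge1$ and put
$$U=\ker\big(\mathcal T\to(B/dB)^\times\big).$$
This subgroup has finite index and contains $J_k\cap\ker\lambda$. Hence there is $e\ge1$ with
$$U\cap J_k=\{\psi\in J_k:\lambda(\psi)\in e\mathbb Z\}. \tag{4}$$

Apply Lemma 5.1 to the subgroup $J_k\cdot(U\cap V_e)$. For large $j$, we can write $w_j=\psi u$ with $\psi\in J_k$ and $u\in U\cap V_e$. Since $\tau(\psi)=0$, (F1) and Proposition 4.2 give, for large $j$,
$$\lambda(\psi)=\lambda(w_j)-\lambda(u)\equiv\lambda(\phi)\pmod e .$$
By (4), $\phi^{-1}\psi\in U$. Hence $\phi^{-1}w_j\in U$, which means that $w_j-\phi\in dB$.

For large $j$ we also have $z_n(w_j)\in d\,\overline{\mathcal C}_n$. Consequently
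$$z_n(\phi)\in d\,\big(z_n(B)+\overline{\mathcal C}_n\big).$$
The group in parentheses is finitely generated, torsion-free and independent of $d$. Since $d$ is arbitrary, $z_n(\phi)=0$.

For general $k$ and $\phi\in J_k$, it follows that $\ell_i(\phi)=W(z_i(\phi))=0$ for $2\le i\le n$. Thus
$$\operatorname{Oh}(S^3_\phi)\equiv q^{6\lambda(\phi)}\pmod{(q-1)^{n+1}},$$
which is the binomial formula.

### Part 2

Both equivalence relations are compatible with connected sum, and $\Gamma_k\mathcal T\subset J_k$. So $\mathcal S/J_k$ is the quotient of the group $\mathcal S/Y_k$ by the subgroup
$$K_k=\{[S^3_\phi]:\phi\in J_k\text{ in some genus}\}.$$

By (F3) and induction on $k$, the homomorphism
$$(z_1,\dots,z_n):\mathcal S/Y_k\to\bigoplus_{i=1}^n\mathcal C_i^{\mathbb Q}$$
is a rational isomorphism. Its image is therefore a full lattice, and its kernel is the finite torsion subgroup $F_k$ of $\mathcal S/Y_k$. By part 1, $(z_2,\dots,z_n)$ vanishes on $K_k$. So it descends to $\mathcal S/J_k$, with image a full lattice.

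By Theorem A, there is $\kappa\in K_k$ with $\lambda(\kappa)=1$. If $y\in\mathcal S/Y_k$ satisfies $z_2(y)=\dots=z_n(y)=0$, then $y-\lambda(y)\kappa\in F_k$. Hence
$$\ker\Big(\mathcal S/J_k\to\bigoplus_{i=2}^n\mathcal C_i^{\mathbb Q}\Big)\ \text{ is the image of }F_k. \tag{5}$$
In particular, this kernel is finite.

### Part 3

By (F2), a finite type invariant has the form $P(z_1,\dots,z_p)$ for a polynomial $P$. We may assume $p>n$. The image of $\mathcal S$ in $\bigoplus_{i\le p}\mathcal C_i^{\mathbb Q}$ is a full lattice, and so is Zariski dense.

The spheres that are $J_k$-equivalent to $S^3$ map onto a subgroup of the linear subspace
$$\Pi=\{z_2=\dots=z_n=0\}.$$
This subgroup contains a vector with $z_1\ne0$, by Theorem A. For $n<i\le p$ we have $2i\ge k$, so it also contains the images of all spheres that are $Y_{2i}$-equivalent to $S^3$. By (F3), it therefore spans $\Pi$, and so is Zariski dense in $\Pi$.

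It follows that the invariant vanishes on $J_k$ in every genus if and only if $P|_\Pi=0$. Likewise, it is $J_k$-invariant if and only if $P$ is invariant under translation by $\Pi$. These are the two assertions. ∎

## 7. Proof of Theorem C

We need to know $\mathcal C_n$ over the integers for small $n$. The triangle insertion used below is the familiar operation of multiplication by Vogel's element $t$.

**Lemma 7.1.** *We have $\mathcal C_2\cong\mathbb Z$, $\mathcal C_3\cong\mathbb Z$ and $\mathcal C_4\cong\mathbb Z^2$. The first two groups are generated by $\Delta\theta$ and $\Delta^2\theta$, where $\Delta$ replaces a vertex by a triangle.*

*Proof.* The ranks are $1,1,2$ by (F3). It suffices to find generating sets of these sizes.

*Triangle insertion is well defined.* Orient the inserted triangle by drawing it in the plane. View diagrams with two lower and two upper legs as operators, composed by stacking. Let $\mathsf I$ and $\mathsf H$ be the diagrams of those shapes, and let $\mathsf P$ be the crossing.

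The IHX relation writes $\mathsf I$ as a signed sum of $\mathsf H$ and $\mathsf{PH}$. Two AS relations give $\mathsf{PHP}=\mathsf H$. Hence $\mathsf{HI}=\mathsf{IH}$. This says that inserting a triangle at either end of an edge gives the same element.

By connectedness, the result is independent of the chosen vertex. For $n\ge3$, each relation in $\mathcal C_{n-1}$ leaves some vertex untouched. We thus get a homomorphism $\Delta:\mathcal C_{n-1}\to\mathcal C_n$, whose image contains every graph with a triangle.

*Loops and double edges.* Let $n\ge2$. A graph with a loop edge is zero: apply IHX at the adjacent edge, and the other two terms cancel by AS. If two vertices are joined by a double edge, apply IHX at the third edge of one of them. Both other terms contain a triangle.

So $\mathcal C_n$ is generated by graphs with a triangle and by simple triangle-free graphs. The connected simple triangle-free cubic graphs on at most eight vertices are $K_{3,3}$, the cube and the Wagner graph [RW].

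*The case $n=2$.* A graph with a triangle comes from $\theta$ or from the dumbbell graph. In the second case it has a loop edge. So $\Delta\theta$ generates $\mathcal C_2$.

*The case $n=3$.* Apply IHX at an edge $uv$ of $K_{3,3}$. Each other neighbour of $u$ is adjacent to each other neighbour of $v$, so both other terms contain a triangle. Hence $\mathcal C_3=\Delta\mathcal C_2$.

*The case $n=4$.* Let $uv$ be an edge of the cube. Label the other neighbours of $u$ and $v$ as $u_1,u_2$ and $v_1,v_2$, with $u_i$ adjacent to $v_i$. Apply IHX at $uv$.

One term attaches $u_1,v_1$ to the same new vertex, and so contains a triangle. The other attaches $u_1,v_2$ to one new vertex and $u_2,v_1$ to the other. It is simple and triangle-free. It has a 5-cycle, through the edge opposite to $uv$, so it is the Wagner graph. Hence $\mathcal C_4$ is generated by $\Delta^3\theta$ and the cube. ∎

*Proof of Theorem C.* By Lemma 7.1, the map $\mathcal C_n\to\mathcal C_n^{\mathbb Q}$ is injective for $n=2,3,4$. By (F3), $G_{2n}\cong\mathcal C_n$ for these $n$. Also $G_3=G_5=G_7=G_9=0$ and $\mathcal S/Y_3\cong\mathbb Z$. Hence $\mathcal S/Y_k$ is torsion-free for $3\le k\le10$.

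By (5), $(z_2,\dots,z_n)$ is injective on $\mathcal S/J_k$ in this range. The ranks in the table follow from Theorem B(2).

It remains to compare $z_2,z_3$ with $\ell_2,\ell_3$. Let $c$ be the eigenvalue of the Casimir element on the adjoint representation of $\mathfrak{sl}_2$, for the metric defining $W$. Then $W(\theta)=\pm3c$, and inserting a triangle multiplies $W$ by $\pm c/2$. The equality $W(z_1)=6\lambda$ gives $|W(\theta)|=12$. Therefore
$$|W(\Delta^{n-1}\theta)|=12\cdot2^{n-1}. \tag{6}$$
So $W$ is injective on $\mathcal C_2^{\mathbb Q}$ and $\mathcal C_3^{\mathbb Q}$, and we may replace $z_2,z_3$ by $\ell_2,\ell_3$.

Finally, by Theorem A, every class in $\mathcal S/J_5$ has a representative with $\lambda=0$. So $G_4$ surjects onto $\mathcal S/J_5$, and (6) gives $\ell_2(\mathcal S)=24\mathbb Z$. The Poincaré sphere has $\ell_2=24$ [PR], so it generates $\mathcal S/J_5=\mathcal S/J_6$. ∎

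**Remark.** The range of the binomial formula is sharp. For $n\ge2$, surgery along $\Delta^{n-1}\theta$ gives a sphere with a gluing map in $J_{2n}$. It has $\lambda=0$, while $\lambda_n=\ell_n\ne0$ by (6).
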